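\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\partial}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\can}{can}

\begin{document}

\title[Uniqueness of Ricci flow by induction on scales]{Uniqueness of Ricci flow through singularities by induction on scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
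We give a short proof of the theorem of Bamler and Kleiner that a $3$-dimensional Ricci flow through singularities is determined by its initial time-slice. We obtain the theorem in its general form: the precision of the canonical neighborhoods is a universal constant, and the time-slices may be non-compact, collapsed or singular. The proof improves an almost isometry from one curvature scale to the next, on a fixed time-interval. It does not use the classification of $\kappa$-solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Perelman expected his Ricci flow with surgery to converge to a canonical flow through singularities as the surgery scale tends to zero \cite{P1,P2}. Kleiner and Lott constructed subsequential limits \cite{KL2}. Bamler and Kleiner then confirmed the expectation by showing that such a flow is determined by its initial data \cite{BK}.

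The proof in \cite{BK} builds an almost isometry between two flows by induction on time. At each step its domain is cut along necks and enlarged by caps, and thirteen a priori assumptions involving sixteen parameters are verified anew. Haslhofer carried this proof over to higher dimensions, and remarked that the classification of $\kappa$-solutions \cite{B2,BDS} would simplify some of its steps \cite{Has}. We are not aware of a different proof.

In this paper we fix the time-interval and argue by induction on the curvature scale. The domain of the almost isometry is a sublevel set of a curvature function, and the induction hypothesis is one inequality. We make no decomposition into necks and caps, and we solve no nonlinear boundary value problem. The main external inputs are the ones already used in \cite{BK}: Perelman's compactness theorem, an inequality of Anderson and Chow, and the rigidity theorems of Hamilton and Brendle for steady solitons. No result of \cite{BK} is assumed.

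\subsection{Background and setup}
A \textbf{Ricci flow spacetime} $(\M,t,\D_t,g)$ consists of a $4$-manifold $\M$, a submersion $t:\M\to[0,\infty)$ with $\D\M=t^{-1}(0)$, a vector field $\D_t$ with $\D_t t=1$, and a metric $g$ on $\ker dt$ with $\mathcal L_{\D_t}g=-2\Ric$. We write $\M_s$ and $\M_{[a,b]}$ for time-slices and time-slabs. The trajectories of $\D_t$ are called \textbf{worldlines}. If the worldline of $x$ reaches time $s$, we say that $x$ \textbf{survives} until then and denote the resulting point by $x(s)$.

The spacetime is \textbf{$(0,T)$-complete} if every path $[0,s_0)\to\M_{[0,T]}$ along which $|{\Rm}|$ is bounded has a limit at $s_0$, provided that it is a path of finite length in a time-slice or a trajectory of $\pm\D_t$.

A \textbf{$\kappa$-solution} is a connected, complete, $3$-dimensional Ricci flow on an interval $(-\infty,b]$ that has $\sec\ge0$, $R>0$ and bounded curvature on compact time-intervals, and is $\kappa$-noncollapsed at all scales. A point $x\in\M$ satisfies the \textbf{$\eps$-canonical neighborhood assumption} if there are a time-slice $(\ov M,\ov g)$ of a $\kappa$-solution, for some $\kappa>0$, a point $\ov x$ with $R(\ov x)=1$, a number $\lambda>0$ and an embedding $\psi:B(\ov x,\eps^{-1})\to\M_{t(x)}$ such that
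\[ \psi(\ov x)=x,\qquad \|\lambda^{-2}\psi^*g-\ov g\|_{C^{[1/\eps]}}<\eps . \]
We call $(\ov M,\ov g,\ov x)$ a \textbf{model} at $x$. The assumption holds \textbf{at scales $(0,r)$} if it holds wherever $|{\Rm}|>r^{-2}$. These are the definitions of \cite{BK}, up to normalizations that only affect the values of $\eps$ and $r$.

\subsection{Statement of the main result}

\begin{theorem}[Uniqueness of Ricci flow spacetimes; {\cite[Theorem 1.3]{BK}}]\label{thm_main}
The following holds for a universal constant $\eps_{\can}>0$. Let $T\in(0,\infty]$ and $r>0$. Suppose that the Ricci flow spacetimes $(\M,t,\D_t,g)$ and $(\M',t',\D_{t'},g')$ are $(0,T)$-complete and satisfy the $\eps_{\can}$-canonical neighborhood assumption at scales $(0,r)$. Then every isometry $\iota:\M_0\to\M'_0$ has exactly one extension to a diffeomorphism $I:\M_{[0,T]}\to\M'_{[0,T]}$ with
\[ t'\circ I=t,\qquad I_*\D_t=\D_{t'},\qquad I^*g'=g. \]
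\end{theorem}

Together with the existence theorem of \cite{KL2}, this gives the canonical flow that Perelman asked for. Bamler and Kleiner deduce Theorem~\ref{thm_main} from quantitative stability theorems, which are of independent interest. Our argument bypasses those theorems and does not reprove them.

\subsection{A sketch of the proof, and its sources}
Let $\rho\approx R^{-1/2}$ be the curvature scale. Roughly, an \emph{$r$-comparison} is a map $\{\rho>r\}\to\M'$ that preserves $g$ and $\D_t$ up to a scale-invariant error $\eta(r/\rho)^3$, where $\eta$ is universal. For a fixed small $r$ and a short time, transporting $\iota$ along worldlines gives an $r$-comparison. We show that any $r$-comparison can be replaced by an $r/2$-comparison. Iterating this yields an isometry.

The replacement has two steps. First we move the map into harmonic gauge by a Picard iteration. The exponent $3$ is chosen so that the scalar curvature itself is a barrier for the correction. In this gauge the error is much smaller than required on $\{\rho>Lr\}$, if $L$ is large.

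Second, we discard the map on $\{\rho\lesssim Lr\}$. There both flows are close to $\kappa$-solutions, and we prove that a comparison between $\kappa$-solutions is asymptotic, as $t\to-\infty$, to a unique local isometry (Proposition~\ref{prop_rigidity}). Because of their uniqueness, these isometries fit together. An ODE estimate along worldlines (Lemma~\ref{lem_drift}) shows that they can be glued to the map from the first step with a loss that does not depend on $L$. We prove the rigidity statement by hand for Bryant solitons. The general case follows by running the same induction on the $\kappa$-solutions themselves.

Several ideas come from \cite{BK}. These are the use of harmonic map heat flow for the inverse map, the weight $R^{p}$ with $p>1$, the vanishing theorem (Lemma~\ref{lem_vanishing}, whose proof we repeat) and its use in a blow-up argument, the appeal to Hamilton and Brendle where the curvature is nearly stationary, and the detection of the scale of a Bryant soliton from $R$ and $\nabla R$. Correcting an approximate symmetry by solving for a vector field, and iterating an improvement of errors, are modeled on Brendle's work \cite{B1,B2}. Lemmas~\ref{lem_slow}(b) and~\ref{lem_connected} are close to results of Kleiner and Lott on bad worldlines and connectedness \cite{KL2}. To our knowledge, the induction on scales, Lemma~\ref{lem_drift} and Proposition~\ref{prop_rigidity} are new.

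\section{Organization and conventions}
Sections~\ref{sec_prelim}--\ref{sec_prep} contain definitions and basic lemmas. The first step of the induction is carried out in Section~\ref{sec_gauge}, and the second in Sections~\ref{sec_bryant} and~\ref{sec_step}. Theorem~\ref{thm_main} is proved in Section~\ref{sec_proof}.

The letters $c,C$ denote positive universal constants that may change from line to line; $C_m$ may also depend on $m$. A condition such as $\eps\le\ov\eps(\alpha)$ means that $\eps$ is sufficiently small in terms of $\alpha$. The parameters are chosen in the order $\eta,\alpha,L$, followed by $\eps,r,\tau$. We do not assume orientability.

All maps between spacetimes are time-preserving. A smooth map is \textbf{exact} if it pulls back $g'$ to $g$ and sends $\D_t$ to $\D_{t'}$; it need not be injective. We denote by $P(x,a)$ the set of points $y(s)$ with $y\in B(x,a)$ and $t(x)-a^2\le s\le t(x)$. It is \textbf{unscathed} if $B(x,a)$ is relatively compact and survives for all such $s$ in the time-interval of the flow. Convergence of flows means smooth pointed convergence via $\D_t$-preserving embeddings, where the ends of the time-intervals may vary along the sequence. We pass to subsequences without comment.

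\section{Preliminaries}\label{sec_prelim}

\subsection{Results from the literature}

\begin{theorem}\label{thm_known}
In dimension $3$ the following holds.
\begin{enumerate}
\item \textup{(Perelman \cite{P1,P2}; see \cite[Sections 38--51]{KL1})} There is a $\kappa_0>0$ such that every $\kappa$-solution is a $\kappa_0$-solution or is round, that is, of constant curvature. The pointed $\kappa_0$-solutions on $(-\infty,0]$ with $R(x,0)=1$ form a compact family. In particular $|\nabla^m{\Rm}|\le C_mR^{1+m/2}$. A $\kappa$-solution has $\sec>0$ unless it is covered by the shrinking round cylinder.
\item \textup{(Hamilton \cite{H2})} On a $\kappa$-solution $\D_tR\ge0$, and for $s<t$
\[ R(y,s)\le \exp\big(d_s^2(x,y)/2(t-s)\big)\,R(x,t). \]
\item \textup{(Hamilton \cite{H3}, Brendle \cite{B1})} A complete, simply connected, eternal Ricci flow with bounded positive sectional curvature, on which $R$ attains its spacetime maximum, is a steady gradient soliton. If it is $\kappa$-noncollapsed, then it is a Bryant soliton (of some scale).
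\item \textup{(Anderson--Chow \cite[Section 3]{AC})} If $R>0$ and $H$ solves the Lichnerowicz heat equation $\D_tH=\Delta_LH$, then
\[ (\D_t-\Delta-2\nabla\log R\cdot\nabla)\,\big(|H|^2/R^2\big)\le0. \]
\end{enumerate}
\end{theorem}

We also use Shi's derivative estimates and short-time existence theorem \cite{Shi}, and the fact that a complete Ricci flow with bounded curvature is determined by its initial metric \cite{CZ}. We call the latter \emph{classical uniqueness}.

\subsection{Curvature scale}
From now on $\M$ usually denotes a time-slab over $[0,\tau]$ with $\tau\le1$. We call it \textbf{$\eps$-normalized} if it is $(0,\tau)$-complete and satisfies the $\eps$-canonical neighborhood assumption wherever $|{\Rm}|\ge1$. On such a slab we set
\[ u:=R+100(1+\sqrt t\,),\qquad \rho:=u^{-1/2},\qquad \ell:=\min\{\rho,\sqrt t\,\}. \]
On a $\kappa$-solution we set $u:=R$ and $\rho:=\ell:=R^{-1/2}$. When we rescale a flow, we rescale $u$ as a curvature and $\rho,\ell$ as lengths.

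\begin{lemma}[Local geometry]\label{lem_local}
If $\eps\le\ov\eps$, then the following holds on $\eps$-normalized slabs and on $\kappa$-solutions, for a universal $c_1>0$.
\begin{enumerate}
\item The ball $B(x,10c_1\rho(x))$ is relatively compact. It survives for time $(10c_1\rho(x))^2$ in both directions, within the time-interval of the flow. On the resulting product $Q^*(x)$ we have $\frac12u(x)\le u\le2u(x)$.
\item $|\nabla^m{\Rm}|\le C_mu\,\ell^{-m}$ for all $m\ge0$.
\item If $h$ is a symmetric $2$-tensor with $|h|\le c\,\ell/\rho$, then $(\D_t-(g+h)^{ij}\nabla^2_{ij})u\ge cu^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat slabs; the other case is easier. Where $|{\Rm}|\ge1$, the models give
\[ |{\Rm}|\le CR,\qquad |\nabla R|\le CR^{3/2},\qquad |\nabla^2R|+|\D_tR|\le CR^2. \]
Hence $u\ge90$ and $|{\Rm}|\le Cu$ everywhere. Integrating these bounds along geodesics and worldlines and using completeness gives (a). Shi's estimates give (b). Next,
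\[ (\D_t-\Delta)u=2|{\Ric}|^2+50t^{-1/2}\ge c(u^2+t^{-1/2}). \]
We have $|\nabla^2u|\le Cu^2$ where $|{\Rm}|\ge1$, and $(\ell/\rho)|\nabla^2u|\le Ct^{-1/2}$ elsewhere, by (b). This gives (c).
\end{proof}

We write $Q(x)$ for the product defined like $Q^*(x)$, with $c_1$ in place of $10c_1$. The \textbf{standard chart} at $x$ is obtained by rescaling so that $\ell(x)=1$ and pulling back $P(x,c)$ by $\exp_x$. In this chart all derivatives of the metric are bounded by universal constants, whether or not $\M$ is collapsed at $x$.

\begin{lemma}[Limits]\label{lem_limits}
Let $\M_k$ be $\eps_k$-normalized, with $\eps_k\to0$. Let $x_k\in\M_k$ be points with non-round models and $R(x_k)\to\infty$. Rescale $\M_k$ by factors comparable to $R(x_k)$.
\begin{enumerate}
\item The flows $(\M_k,x_k)$ subconverge, from their initial time up to the final time of $Q(x_k)$, to a complete flow $N$ with bounded curvature. Each time-slice of $N$ is a time-slice of a $\kappa$-solution. If $N$ is ancient, then up to the time of its basepoint it is a $\kappa_0$-solution.
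\item Suppose that some time-slices of the $\M_k$ converge to the initial metric of a complete flow with bounded curvature on a compact time-interval. Then the $\M_k$ converge to this flow, as far as their time-intervals allow.
\end{enumerate}
The same holds for any sequence of pointed $\kappa_0$-solutions.
\end{lemma}

\begin{proof}
(a) The rescaled injectivity radius is bounded below at $x_k$, and hence on $Q(x_k)$. So the models at the last point of the worldline of $x_k$ in $Q(x_k)$ subconverge, and so do the time-slices through that point. Where $|{\Rm}|\ge1$ we have $-C\le\D_tR^{-1}\le o(1)$, by Theorem~\ref{thm_known}(a),(b). Therefore bounded balls survive backward for any bounded rescaled time, or until the initial time, with $R$ bounded above and away from zero. The models bound all derivatives of the curvature, so we obtain a limit $N$.

On $N$ we have $\sec\ge0$ and $\D_tR\ge0$, so it is complete and has bounded curvature. Each time-slice is a limit of models. If it is not $\kappa_0$-noncollapsed, then it is round, and hence homothetic to all later slices. This cannot happen up to the time of the basepoint.

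(b) By Lemma~\ref{lem_local}(a), for large $k$ each bounded ball survives forward with bounded curvature, and neither the time nor the bound depends on the ball. The resulting limit is the given flow, by classical uniqueness. Now repeat this finitely many times.

For $\kappa_0$-solutions, (a) is Theorem~\ref{thm_known}(a), and (b) has the same proof.
\end{proof}

\subsection{Removing round components}
At small scales only spherical space forms can be collapsed. We set these aside, since classical uniqueness applies to them.

\begin{lemma}\label{lem_round}
Let $\M,\M'$ be $\eps$-normalized over $[0,\tau]$, with $\eps\le\ov\eps$, and let $\iota:\M_0\to\M_0'$ be an isometry. There is an open set $\M^\circ\subset\M$, which is a union of components of time-slices and contains the past of each of its points, with the following properties.
\begin{enumerate}
\item Every exact map $\M^\circ\to\M'$ that agrees with $\iota$ at time $0$ extends to such a map on $\M$.
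\item Let $x\in\M^\circ$ and $R(x)\ge100$. Then no model at $x$ is round. The same holds at $\psi(x)$ if $\psi:B(x,10R(x)^{-1/2})\to\M'_{t(x)}$ is a map for which $\psi^*g'$ is sufficiently $C^2$-close to $g$ at scale $R(x)^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a component $K$ of a time-slice \emph{pinched} if it is compact and $1\le\min_K\sec\le\max_K\sec\le2\min_K\sec$. By \cite{H1} and completeness, its forward worldlines sweep out a closed product, which ends at time $\tau$ or when $R\to\infty$ everywhere on $K$. Let $Z$ be the union of these products and let $\M^\circ:=\M\setminus Z$.

If two of the products meet a small product neighborhood of a point, then both contain its last time-slice, so they are nested. Consider nested products with initial times $t_i\searrow t_\infty$. As $\min R$ is non-decreasing, the curvature of the initial slices is uniformly bounded, and it stays bounded for a definite time. By completeness the products extend to a pinched component at time $t_\infty$. Thus $Z$ is a locally finite disjoint union of maximal products, and $\M^\circ$ is open.

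A maximal product either starts at time $0$ or continues slightly backward into $\M^\circ$. In both cases we are given a local isometry on one of its compact slices. By classical uniqueness and the completeness of $\M'$, its transport along worldlines is defined and exact. This proves (a).

If one of the models in (b) were round, then $\sec$ would be close to $R(x)/6$ on $B(x,10R(x)^{-1/2})$. By Myers' theorem this ball would be a pinched component, contrary to $x\in\M^\circ$.
\end{proof}

\section{Comparisons}\label{sec_comp}
A \textbf{pair} $(\M,\M')$ is one of the following:
\begin{enumerate}[label=(\Alph*)]
\item two $\eps$-normalized slabs over $[0,\tau]$, with $\eps\le\ov\eps$, and an isometry $\iota:\M_0\to\M'_0$;
\item two $\kappa_0$-solutions on the same time-interval; here we set $\M^\circ:=\M$.
\end{enumerate}
Sets such as $\{\rho>r\}$ are always taken inside $\M^\circ$. A map from an open subset of $\M$ to $\M'$ is \textbf{admissible} if it is a local diffeomorphism. In case (A) we require this only for $t>0$, and we ask that the map be continuous and agree with $\iota$ at $t=0$. For such a map $\phi$ we put
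\[ h:=\phi^*g'-g,\qquad V:=\phi^*\D_{t'}-\D_t,\qquad e(\phi):=\ell^{-1}|h|+|\nabla h|+|V|. \]
Let $\eta>0$ be a small universal constant, and set $w_r:=\eta r^3u^2$.

\begin{definition}[Comparison]\label{def_comp}
An \textbf{$r$-comparison} is an admissible map $\phi:\{\rho>r\}\to\M'$ with $e(\phi)\le w_r$.
\end{definition}

This notion is scale-invariant. Note that
\begin{equation}\label{eq_small}
|h|\le \ell w_r=\eta\,(\ell/\rho)(r/\rho)^3\le\eta\,\ell/\rho\qquad\text{on }\{\rho>r\}.
\end{equation}
In case (B) we say that $\phi$ is \textbf{asymptotic} to an exact map $I:\M\to\M'$ if $d(\phi,I)\to0$ as $t\to-\infty$ along every worldline on which $R\to0$.

\section{Preparatory results}\label{sec_prep}
This section contains three facts about $\kappa$-solutions. The first describes the curvature that persists as $t\to-\infty$.

\begin{lemma}[The distant past]\label{lem_slow}
Let $N\times(-\infty,0]$ be a $\kappa_0$-solution and let $a>0$.
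\begin{enumerate}
\item If $t_k\to-\infty$ and $R(x_k,t_k)\ge a$, then every limit of the flow based at $(x_k,t_k)$ is a Bryant soliton.
\item The closed set $S_a:=\{x: R(x,t)\ge a\text{ for all }t\}$ is discrete. Consequently $R\to0$ as $t\to-\infty$ along a dense set of worldlines, and the subset $\{R<a\}$ of spacetime is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in S_a$, so that $R(x,t)\searrow a'\ge a$ as $t\to-\infty$. Any limit of the flow based at $(x,t)$, $t\to-\infty$, is eternal and has $R\equiv a'$ along the worldline of $x$. Letting $t\to+\infty$ in Theorem~\ref{thm_known}(b) shows that $R\le a'$ on this limit. Being eternal, the limit is neither compact nor covered by the cylinder. So it has $\sec>0$ and is diffeomorphic to $\R^3$. By Theorem~\ref{thm_known}(c) it is the Bryant soliton with tip $x$ and maximal scalar curvature $a'$.

Hence there are $D,\mu>0$ and $t_0$ such that, for all $t\le t_0$, we have $R<a$ on $\D B_t(x,D)$ and $\Ric\ge\mu$ on $B_t(x,D)$. Suppose that $y\in B_{t_0}(x,D)$ and $R(y,t)\ge a$ for some $t\le t_0$. Since $\D_tR\ge0$, the point $y$ does not lie on $\D B_s(x,D)$ for any $s\in[t,t_0]$. Therefore
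\begin{equation}\label{eq_trap}
e^{\mu(t_0-t)}d_{t_0}(x,y)\le d_t(x,y)<D .
\end{equation}
If $y\in S_a$, this forces $y=x$. So $S_a$ is discrete, and $\bigcup_{a>0}S_a$ is countable. Any two points of $N\setminus S_a$ are joined by a path in $N\setminus S_a$, and this path lies in $\{R<a\}$ at all sufficiently early times. As $\{R<a\}$ contains the past of each of its points, (b) follows.

In (a), the points $x_k$ stay in a compact subset of $N$. Otherwise a limit based at $(x_k,0)$ would split off a line \cite[Theorem 5.35]{MT}, and so be covered by the cylinder, while having $R\ge a$ along an entire worldline. Thus $x_k\to x\in S_a$. By (\ref{eq_trap}) we have $d_{t_k}(x,x_k)<D$ for large $k$, which proves (a).
\end{proof}

The second fact says that, measured in units of $R$, the distance between nearby worldlines contracts at a definite rate. On a cylinder the reason is that $R$ grows, and at the tip of a Bryant soliton the reason is that $\Ric>0$.

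\begin{lemma}[Drift estimate]\label{lem_drift}
There is a universal $c_0>0$ such that the following holds. Let $N$ be a Ricci flow whose time-slices are time-slices of $\kappa$-solutions, and let $I:N\to N'$ be an exact map to a connected Ricci flow. Fix $x\in N$ and write $R=R(x,t)$. Let $\beta>0$ and let $\gamma(t)\in N'$ be a Lipschitz curve such that
\[ |\gamma'|\le\beta R^2,\qquad \beta R^{3/2}\le c_0^2 . \]
Then the function $\big(d_t(\gamma(t),I(x))-\beta R/c_0\big)_+$ is non-increasing.
\end{lemma}

\begin{proof}
On a $\kappa$-solution, the least eigenvalue of $\Ric$ and $\D_tR/R$ are both non-negative. If the first vanishes, then the solution is covered by the cylinder, and the second equals $R$. By compactness their sum is at least $cR$. Since $|\nabla{\Rm}|\le CR^{3/2}$, there is a $c_0>0$ such that
\[ \mu+\D_tR/R\ge c_0R, \]
where $\mu$ is the infimum of the Ricci curvature on $B_t(x,c_0R^{-1/2})$.

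The map $I$ is a Riemannian covering. So $\Ric\ge0$ on $N'$, and $\Ric\ge\mu$ on the ball of the same radius about $I(x)$. Let $d:=d_t(\gamma(t),I(x))$, and note that $\beta R/c_0\le c_0R^{-1/2}$. At almost every time at which $d\ge\beta R/c_0$, we get
\[ d'\le\beta R^2-\mu\min\{d,c_0R^{-1/2}\}\le\beta R^2-\mu\beta R/c_0\le\beta\,\D_tR/c_0. \qedhere \]
\end{proof}

The third fact is a special case of the Vanishing Theorem of \cite{BK}.

\begin{lemma}[Vanishing]\label{lem_vanishing}
If $\D_tH=\Delta_LH$ on a $\kappa_0$-solution and $|H|/R^{3/2}$ is bounded, then $H\equiv0$.
\end{lemma}

\begin{proof}
As $R$ is bounded, $S:=\sup|H|/R$ is finite. Suppose that $S>0$. Then $R$ is bounded away from zero along any sequence of points at which $|H|/R\to S$. On a limit based at these points the supremum is attained. So $|H|\equiv SR$ there, by Theorem~\ref{thm_known}(d) and the strong maximum principle. Hence $R$ is bounded away from zero on the limit, which contradicts Lemma~\ref{lem_slow}(b).
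\end{proof}

\section{Change of gauge and interior decay}\label{sec_gauge}
In this section we improve a comparison at scales much larger than $r$.

\begin{proposition}[Improvement at large scales]\label{prop_gauge}
There is a universal $C_*<\infty$ such that if
\[ \eta\le\ov\eta,\qquad \alpha>0,\qquad L\ge\underline L(\alpha),\qquad \eps\le\ov\eps(\alpha),\qquad \tau\le\ov\tau(\alpha), \]
then the following holds; the last two conditions only concern pairs of type \textup{(A)}. For every $r$-comparison $\phi$ there is an admissible map $\phi^\sharp:\{\rho>Lr\}\to\M'$ such that, with $h^\sharp:=\phi^{\sharp*}g'-g$,
\[ d(\phi^\sharp,\phi)\le C_*\ell^2w_r,\qquad |\nabla^mh^\sharp|\le C_m\ell^{1-m}w_r,\qquad e(\phi^\sharp)\le\alpha w_r . \]
\end{proposition}

We start with the linear problem. Put $\hat g:=\phi^*g'$, and for a vector field $X$ tangent to the time-slices put
\[ \LL X:=\D_tX-\hat g^{ij}\nabla^2_{ij}X-\Ric(X),\qquad [X]:=\ell^{-2}|X|+\ell^{-1}|\nabla X| . \]

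\begin{lemma}\label{lem_linear}
If $\eta\le\ov\eta$, and $F$ is a vector field on $\{\rho>r\}$ that is smooth after the initial time and satisfies $|F|\le\beta u^2$, then $\LL X=F$ has a solution with $[X]\le C\beta u^2$ on $\{\rho>2r\}$.
\end{lemma}

\begin{proof}
In the evolution of $|X|^2$, the Ricci term cancels the time derivative of the metric. So a solution satisfies
\[ (\D_t-\hat g^{ij}\nabla^2_{ij})|X|\le|F|\qquad\text{where }X\ne0 . \]
By (\ref{eq_small}) and Lemma~\ref{lem_local}(c), the function $C\beta u$ is a supersolution of this inequality.

Fix a time $t_0$, positive in case (A), and a compact set $K\subset\{\rho>r,\ t\ge t_0\}$. Subdivide time so finely that each slab of $K$ lies inside a compact product domain in $\{\rho>r\}$ with smooth lateral boundary. Solve $\LL X=F$ on these domains in turn, with zero lateral values. Start with $X=0$ at time $t_0$. To pass from one domain to the next, multiply $X$ by a cutoff function that equals $1$ near $K$. By the maximum principle, $|X|\le C\beta u=C\beta u^2\rho^2$ throughout.

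Now let $\rho(x)>2r$ and $t(x)\le c_1^2\rho^2(x)$, in case (A). Assume that $K$ contains the part of $P(x,2c_1\rho(x))$ with $t\ge t_0$. Let $d$ be the distance to the worldline of $x$. On $\{d\le c\rho(x)\}$ we have $\nabla^2d^2\le Cg$ and $\D_td^2\ge-C$ in the barrier sense. So for $t\le t(x)$ the function $C\beta u^2(x)(d^2+Ct)$ is a supersolution there, and it dominates $|X|$ on the parabolic boundary. Hence $|X|\le C\beta u^2t$ at $x$.

Let $K$ exhaust the domain and let $t_0$ tend to $0$ or $-\infty$. By interior estimates we obtain a solution with $|X|\le C\beta u^2\ell^2$ on $\{\rho>2r\}$. The same argument gives this bound on $\{\rho>\sqrt2\,r\}$, which contains the standard charts at points of $\{\rho>2r\}$. In these charts $\hat g$ is uniformly close to $g$, so the interior $W^{2,1}_6$-estimate applies \cite{LSU}. It bounds $\ell^{-1}|\nabla X|$ by $C\beta u^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_gauge}]
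Write $w=w_r$.

\emph{Step 1: The gauge.} We look for a map $\chi=\exp X$ that solves the harmonic map heat flow from $(\hat g,\D_t+V)$ to $(g,\D_t)$. In a standard chart the equation reads
\[ \D_t\chi+V^i\D_i\chi=\hat g^{ij}\big(\D^2_{ij}\chi-\hat\Gamma^k_{ij}\D_k\chi+\Gamma_\chi(\D_i\chi,\D_j\chi)\big). \]
Here $\chi=E(x,t,X)$ for a smooth function $E=x+X+O(|X|^2)$. At $X=0$, $h=0$, $V=0$ the equation holds, and its linearization in $X$ is $\D_tX-\Delta X-\Ric(X)=0$. So after multiplication by $(\D_XE)^{-1}$ it takes the form
\[ \LL X=G(X). \]
The term $G$ is a smooth function of $(x,t)$ and $(X,\D X,h,\nabla h,V)$, with universal bounds. It vanishes, together with its derivative in $(X,\D X)$, when the latter five arguments are zero. Hence, as long as $\ell[X]$ and $\ell[Y]$ are small,
\begin{equation}\label{eq_G}
|G(0)|\le Cw,\qquad |G(X)-G(Y)|\le C\ell\,\big(w+[X]+[Y]\big)\,[X-Y].
\end{equation}

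Let $\zeta$ be any smooth cutoff function supported in $\{\rho>2r\}$ and equal to $1$ on $\{\rho\ge3r\}$. Set $X_0:=0$, and use Lemma~\ref{lem_linear} to solve successively
\[ \LL X_1=\zeta G(0),\qquad \LL(X_{n+1}-X_n)=\zeta\big(G(X_n)-G(X_{n-1})\big). \]
By (\ref{eq_small}), (\ref{eq_G}) and induction, $[X_{n+1}-X_n]\le C(C\eta)^nw$ on $\{\rho>2r\}$ if $\eta\le\ov\eta$. So the $X_n$ converge to a field $X$ with $[X]\le Cw$. It solves $\LL X=G(X)$ on $\{\rho>3r\}$, and is smooth there by interior regularity.

In standard charts $\chi$ is $C\ell w$-close to the identity in $C^1$. Inverting it near the center of each chart gives a smooth right inverse $f$ on $\{\rho>5r\}$. Let $\phi^\sharp:=\phi\circ f$. This map is admissible, and
\[ d(\phi^\sharp,\phi)\le C_*\ell^2w,\qquad |h^\sharp|\le C\ell w . \]
The identity is a harmonic map heat flow from $(g+h^\sharp,\D_t+V^\sharp)$ to $(g,\D_t)$. This means that $V^\sharp=(g+h^\sharp)^{ij}(\Gamma_g-\Gamma_{g+h^\sharp})_{ij}$. Hence $g+h^\sharp$ solves the Ricci--DeTurck equation with background $g$ \cite{DT}. This is a strictly parabolic system whose linearization is $\D_tH=\Delta_LH$. Its solutions of small supremum norm have all interior derivatives bounded by multiples of that norm (see \cite{Shi} and \cite[Proposition 2.5]{Ba}). So on $\{\rho>8r\}$
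\begin{equation}\label{eq_der}
\ell^m|\nabla^mh^\sharp|(x)\le C_m\sup_{P(x,c\ell(x))}|h^\sharp|,\qquad |V^\sharp|\le C|\nabla h^\sharp| .
\end{equation}
This proves the first two assertions.

\emph{Step 2: Decay.} By (\ref{eq_der}) it remains to show, for any given $\alpha'>0$, that $|h^\sharp|\le\alpha'\ell w$ on $\{\rho>Lr/2\}$ if $L$ is large and $\eps,\tau$ are small. Suppose this fails at points $x_k$ in a sequence of pairs, with $\rho(x_k)/r_k\to\infty$ and $\eps_k,\tau_k\to0$. Let
\[ H_k:=h^\sharp_k/(\ell w)(x_k). \]
The denominators tend to $0$ by (\ref{eq_small}). So by (\ref{eq_der}), on any limit of the flows at scale $\ell(x_k)$, the $H_k$ subconverge to a solution of $\D_tH=\Delta_LH$. It is non-zero at the basepoint and is bounded by a multiple of $\ell u^2$.

Suppose first that the pairs are of type (A) and $(tu)(x_k)\to0$. We rescale so that $t(x_k)=1$ and pull back by $\exp_{x_k}$. By Lemma~\ref{lem_local} the limit is the static flow $\R^3\times(0,1]$, and $|H|\le C\sqrt t$. So $H\equiv0$, a contradiction.

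Otherwise the pairs are of type (B), or $(tu)(x_k)$ is bounded away from zero and thus $R(x_k)\to\infty$. By Lemmas~\ref{lem_round}(b) and~\ref{lem_limits} there is a limit $N$, on which $u=R$. If $N$ has an initial time, then $\sup|H|$ tends to $0$ at that time, and $H\equiv0$ by the maximum principle. If $N$ is ancient, then $H\equiv0$ by Lemma~\ref{lem_vanishing}. Again we have a contradiction.
\end{proof}

\section{Maps between Bryant solitons}\label{sec_bryant}
We recall the geometry of a Bryant soliton, viewed as a Ricci flow; see \cite{Bry} and \cite[Section 2]{B1}. Its metric is $d\sigma^2+\omega^2(\sigma)g_{S^2}$. Here $\sigma(x,t)$ is the distance to the tip, and the angular coordinate $\theta(x)\in S^2$ is constant along worldlines. Let $v^2$ be the scalar curvature at the tip, which determines the soliton. Then $R=R(\sigma)$ and $\D_t\sigma=-\sqrt{v^2-R}$. As $\sigma\to\infty$, the quantities $\sigma$, $\omega^2$ and $R^{-1}$ are comparable, and the rescaled flow converges to the round cylinder. In particular $\D_tR^{-1}\to-1$, so that
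\begin{equation}\label{eq_slope}
\frac{dR^{-1}}{d\sigma}=\frac{|\nabla R|}{R^2}\longrightarrow\frac1v\qquad\text{as }\sigma\to\infty .
\end{equation}

\begin{lemma}[Rigidity of Bryant solitons]\label{lem_bryant}
Let $\phi$ be a comparison between two Bryant solitons, with $|\nabla^mh|=O(\rho^{-3-m})$ for $m\le3$. Then $\phi$ is asymptotic to an exact map.
\end{lemma}

\begin{proof}
The bounds on $h$ give
\[ R'\circ\phi-R=O(\rho^{-5}),\qquad |\nabla R'|\circ\phi-|\nabla R|=O(\rho^{-6}). \]
By (\ref{eq_slope}) the two solitons have the same $v$, so we may identify them. The first estimate and (\ref{eq_slope}) then give
\begin{equation}\label{eq_radial}
\sigma\circ\phi-\sigma=O(\rho^{-1}).
\end{equation}

Let $x$ be any point other than the tip. Along its worldline, $\rho^2$ and $\omega^2$ are comparable to $|t|$ as $t\to-\infty$. Since $|V|=O(|t|^{-2})$, the curve $\theta(\phi(x,t))$ in $S^2$ has speed $O(|t|^{-5/2})$. So it lies within $O(|t|^{-3/2})$ of a limit point $\Theta(x)$.

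Fix one such point $x_0$, and set $z:=|t|^{-1/2}(\sigma-\sigma(x_0,t))$. In the coordinates $(\theta,z)$, the metrics $|t|^{-1}g_t$ converge to a round cylinder. Along a sequence $t_i\to-\infty$ the maps $\phi(\cdot,t_i)$ converge to a local isometry of this cylinder. By (\ref{eq_radial}) it has the form $(\theta,z)\mapsto(A\theta,z)$ with $A\in O(3)$. The functions $\sigma(x,\cdot)$ and $\sigma(x_0,\cdot)$ are time-translates of one another and have bounded derivative, so $z(x,t)\to0$ for every $x$. Hence $\Theta(x)=A\theta(x)$.

Let $I$ be the isometry of the soliton induced by $A$. Along the worldline of $x$, the radial distance between $\phi$ and $I$ is $O(|t|^{-1/2})$, and the angular distance is $O(\omega|t|^{-3/2})=O(|t|^{-1})$.
\end{proof}

\section{Inductive step: halving the comparison scale}\label{sec_step}

\subsection{Statement of the results}
Fix $\eta\le\min\{\ov\eta,c_0^2/2\}$. Let $\alpha\le\frac18$ be a universal constant, to be determined at the end of this section, and let $L\ge1$ be given by Proposition~\ref{prop_gauge}. An \textbf{improvement} of an $r$-comparison $\phi$ is an $r/2$-comparison $\tilde\phi$ with
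\[ d(\tilde\phi,\phi)\le C_*\ell^2w_r\qquad\text{on }\{\rho>8Lr\}. \]

\begin{lemma}\label{lem_converge}
Let $\phi_0$ be an $r$-comparison, and let $\phi_{j+1}$ be an improvement of $\phi_j$ for each $j\ge0$. Then the $\phi_j$ converge to an exact map $I:\M^\circ\to\M'$ with $d(I,\phi_0)\le2C_*\ell^2w_r$ on $\{\rho>8Lr\}$. In case \textup{(A)} the map $I$ agrees with $\iota$ at time $0$.
\end{lemma}

\begin{proof}
Since $w_{r/2}=w_r/8$, the sequence is locally uniformly Cauchy, with the stated bound. For large $j$ the map $\phi_j$ is locally $2$-bilipschitz on a fixed compact ball about a given point $x$. The image of this ball is compact and contains a ball of definite radius about $\phi_j(x)$. So the limit exists in $\M'$. As $e(\phi_j)\to0$, it is a local isometry on time-slices and maps worldlines to worldlines. Hence it is smooth and exact.
\end{proof}

\begin{proposition}[Halving the scale]\label{prop_step}
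Let $\phi_k$ be $r_k$-comparisons on pairs $(\M_k,\M'_k)$, and assume one of the following.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item The pairs are of type \textup{(A)}, and $\eps_k,\tau_k,r_k\to0$.
\item The pairs and comparisons are the restrictions to $(-\infty,-k]$ of a single pair of type \textup{(B)} and a single comparison.
\end{enumerate}
Then $\phi_k$ has an improvement for all large $k$.
\end{proposition}

\begin{proposition}[Rigidity of $\kappa$-solutions]\label{prop_rigidity}
Every comparison between two $\kappa_0$-solutions is asymptotic to an exact map.
\end{proposition}

The logical order is
\[ \text{Lemma~\ref{lem_bryant}}\ \Rightarrow\ \text{Proposition~\ref{prop_step}(B)}\ \Rightarrow\ \text{Proposition~\ref{prop_rigidity}}\ \Rightarrow\ \text{Proposition~\ref{prop_step}(A)}. \]
The first and third implications have the same proof. We begin with the second.

\begin{proof}[Proof that Proposition~\ref{prop_step}(B) implies Proposition~\ref{prop_rigidity}]
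Let $\phi$ be an $r$-comparison. We may improve it any finite number of times, at the cost of moving the final time back. As $\rho$ is bounded away from zero, after $j$ steps we have $\rho>8L2^{-j}r$ everywhere, if $j$ is large. From then on Proposition~\ref{prop_gauge} supplies improvements by itself, with no further loss of time. Lemma~\ref{lem_converge} gives an exact map $I$ on some interval $(-\infty,b']$, with $d(\phi,I)\le2C_*\eta r^3R$ where $R$ is small. We extend $I$ along worldlines. It remains exact by classical uniqueness.
\end{proof}

\subsection{Local replacements}
We now prove Proposition~\ref{prop_step}. Rescale so that $r_k=1$, and write
\[ w:=\eta u^2,\qquad A_k:=\{\tfrac12<\rho\le8L\}. \]
Let $\phi_k^\sharp$ be the maps from Proposition~\ref{prop_gauge}. Given $x\in A_k$ and $\delta>0$, we call a smooth $\D_t$-preserving map $\psi:P(x,\delta^{-1})\cup Q(x)\to\M'_k$ \textbf{$\delta$-good at $x$} if $P(x,\delta^{-1})$ is unscathed and
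\begin{enumerate}[label=(\roman*)]
\item $|\nabla^m(\psi^*g'-g)|\le\delta$ for all $m\le\delta^{-1}$;
\item in case (A), $\psi=\iota$ at those points of its domain that lie at time $0$;
\item $d(\psi,\phi_k^\sharp)\le3\alpha\eta u/c_0$ on $P(x,\delta^{-1})\cap\{\rho\ge2L\}$.
\end{enumerate}
For small $\delta$ and large $k$, the ratio $\rho(\psi(x))/\rho(x)$ is close to $1$. In case (A) the models at $x$ and $\psi(x)$ are not round, by Lemma~\ref{lem_round}(b). So in both cases Lemma~\ref{lem_limits} applies at these points, and the injectivity radii there are at least $c\rho(x)$.

\begin{claim}\label{cl_exist}
For every $\delta>0$ and all large $k$, there is a $\delta$-good map at each point of $A_k$.
\end{claim}

\begin{proof}
Given points $x_k\in A_k$, it suffices to find $\delta$-good maps along a subsequence. Let $N$ be a limit of $(\M_k,x_k)$ as in Lemma~\ref{lem_limits}. Let $\Omega$ be the part of $\{\rho>L\}\subset N$ up to the time of the basepoint. It contains the past of each of its points. We will find a limit $N'$ of the $\M'_k$, a limit $\phi:\Omega\to N'$ of the $\phi_k^\sharp$, and an exact map $I:N\to N'$.

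Suppose that $N$ has an initial time. By means of $\iota$, the initial slices of the $\M'_k$ converge to that of $N$. By Lemma~\ref{lem_limits}(b) the $\M'_k$ converge to $N':=N$, and we let $I$ be the identity. The $\phi_k^\sharp$ are locally uniformly Lipschitz and agree with $\iota$ initially. So they subconverge on $\Omega$ to a map $\phi$ that agrees with $I$ initially.

Suppose that $N$ is ancient. By Lemma~\ref{lem_slow}(b) there is a point $y\in\Omega$ with $\rho(y)$ as large as we like. Let $y_k\in\M_k$ converge to $y$. If $\rho(y)$ is large, then by Proposition~\ref{prop_gauge} the map $\phi_k^\sharp$ is $C^2$-close to an isometry on $B(y_k,10R(y_k)^{-1/2})$, at the scale of that ball. So the curvatures at $y_k$ and $\phi_k^\sharp(y_k)$ are comparable. By Lemmas~\ref{lem_round}(b) and~\ref{lem_limits}, the flows $(\M'_k,\phi_k^\sharp(y_k))$ subconverge up to time $t(y)$ to a $\kappa_0$-solution $N'$. The part of $\Omega$ up to that time is connected, by Lemma~\ref{lem_slow}(b). So the $\phi_k^\sharp$ subconverge smoothly on it to an $L$-comparison $\phi$, with $|\nabla^mh|=O(\rho^{-3-m})$.

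This comparison is asymptotic to an exact map $I$. In case (B) this follows from Lemma~\ref{lem_bryant}, because $N$ and $N'$ are Bryant solitons by Lemma~\ref{lem_slow}(a). In case (A) it follows from Proposition~\ref{prop_rigidity}. As $I$ is a Riemannian covering, short-time existence and classical uniqueness extend $N'$ and $I$ over the whole time-interval of $N$. By Lemma~\ref{lem_limits}(b) the convergence of the $\M'_k$ extends as well, and then the $\phi_k^\sharp$ subconverge on all of $\Omega$.

In both situations, $\phi$ maps each worldline in $\Omega$ to a curve of speed at most $2\alpha\eta R^2$. Moreover $d(\phi,I)$ vanishes initially, or tends to $0$ as $t\to-\infty$ along a dense set of worldlines. Lemma~\ref{lem_drift} with $\beta=2\alpha\eta$, and continuity, give
\[ d(\phi,I)\le2\alpha\eta R/c_0\qquad\text{on }\Omega . \]
Now transfer $I$ to $\M_k$ and $\M'_k$ by the embeddings that define the convergence. For large $k$ the resulting maps are $\delta$-good at $x_k$.
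\end{proof}

\begin{claim}\label{cl_fit}
There is a $\delta>0$ such that the following holds for all large $k$. If $\psi_x,\psi_y$ are $\delta$-good at $x,y\in A_k$, then
\begin{enumerate}
\item $e(\psi_x)\le\alpha w$ on $Q(x)$;
\item $d(\psi_x,\phi_k^\sharp)\le C\alpha\ell^2w$ on $Q(x)\cap\M_k^\circ$, provided that $\rho(x)\ge4L$;
\item $d(\psi_x,\psi_y)\le\alpha\ell^2w$ on $Q(x)\cap Q(y)$.
\end{enumerate}
The constant $C$ does not depend on $\alpha$ or $L$.
\end{claim}

\begin{proof}
Either $\ell\ge c\rho$ on $Q(x)$, or $Q^*(x)$ reaches time $0$. In the second case (i), (ii) and the Ricci flow equation give $|\psi_x^*g'-g|\le C\delta t$ on $Q(x)$. So in both cases $e(\psi_x)\le C\delta$. As $w\ge c\eta L^{-4}$ on $Q(x)$, this proves (a).

For (b), follow a worldline of $Q(x)$ from the initial time of $Q^*(x)$. Along it, $d:=d(\psi_x,\phi^\sharp_k)$ satisfies $d'\le Cud+C\alpha w$. If the initial time is $0$, then $d$ starts at $0$, and we get $d\le C\alpha tw\le C\alpha\ell^2w$. Otherwise $d$ starts below $C\alpha\rho^2w$, by (iii), and we get $d\le C\alpha\rho^2w\le C\alpha\ell^2w$ on $Q(x)$.

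Suppose that (c) fails at points $z$ along a sequence with $\delta\to0$ and $k\to\infty$. If the pairs are of type (A) and $t(z)$ stays bounded, then eventually both maps are the transport of $\iota$, by (ii). This is absurd. Otherwise $\ell(z)=\rho(z)$ eventually. At times before both $x$ and $y$, the two maps then subconverge to exact maps $I_1,I_2$ between $\kappa_0$-solutions. By (iii) they have the same target, and $d(I_1,I_2)\le CR$ on $\{\rho>2L\}$. So $d(I_1,I_2)\to0$ as $t\to-\infty$ along a dense set of worldlines. Since $\Ric\ge0$, this distance is non-increasing in time, and hence $I_1=I_2$. Both $\psi_x$ and $\psi_y$ preserve $\D_t$, so their distance at $z$ tends to $0$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_step}, concluded}
Fix $\delta$ as in Claim~\ref{cl_fit} and let $k$ be large. Take a maximal net of points $x_i\in A_k$, $i\geq1$, at parabolic scale $c\rho$. For small $c$ the concentric products of one quarter the size of the $Q(x_i)$ cover $A_k$, and the $Q(x_i)$ have multiplicity at most $C$. Choose a partition of unity $\{\zeta_i\}_{i\ge0}$ on $\{\rho>\frac12\}$ as follows. The function $\zeta_0$ depends only on $\rho$, vanishes for $\rho\le6L$ and equals $1$ for $\rho\ge7L$. For $i\ge1$ the function $\zeta_i$ is supported in the product of half the size of $Q(x_i)$. We can arrange that
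\[ \ell|\nabla\zeta_i|+\ell^2|\nabla^2\zeta_i|+\ell^2|\D_t\zeta_i|\le C . \]
Let $\psi_0:=\phi_k^\sharp$, and for $i\ge1$ let $\psi_i$ be $\delta$-good at $x_i$. Define $\tilde\phi(z)$ to be the Riemannian center of mass \cite{Ka} of the points $\psi_i(z)$ with weights $\zeta_i(z)$. Then $\tilde\phi=\phi_k^\sharp$ on $\{\rho\ge7L\}$, and $\tilde\phi=\iota$ at time $0$.

It remains to estimate $e(\tilde\phi)$ at a point $z\in A_k$. Rescale so that $\ell(z)=1$, and put $a:=\alpha w(z)\le8\alpha\eta$. At most $C$ of the supports contain $z$. By Claim~\ref{cl_fit} and Proposition~\ref{prop_gauge}, the corresponding maps satisfy
\[ e(\psi_i)\le Ca,\qquad d(\psi_i,\psi_j)\le Ca\qquad\text{on }B(z,c). \]
We may assume that one of them, say $\psi_1$, is a good map, since otherwise $\tilde\phi=\psi_0$ near $z$. Then the standard charts at $z$ and $\psi_1(z)$ are embeddings on balls of definite size. In particular, the center of mass is well defined if $\alpha$ is small. In these charts
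\[ \D^2_{pq}\psi_i=\Gamma^s_{pq}\D_s\psi_i-\Gamma'_{\psi_i}(\D_p\psi_i,\D_q\psi_i)+O(a),\qquad \D_t\psi_i=O(a). \]
So the differences $Y_i:=\psi_i-\psi_1$ satisfy $|Y_i|+|\D_tY_i|\le Ca$ and $|\D^2Y_i|\le C(|\D Y_i|+a)$. By interpolation, $|\D Y_i|+|\D^2Y_i|\le Ca$ at $z$.

The center of mass is a smooth function of the time, the weights and the points, with universal bounds, and it equals $p$ when all the points equal $p$. Hence $\tilde\phi-\psi_1$ is $O(a)$ at $z$, together with its time derivative and its first two spatial derivatives. It follows that
\[ e(\tilde\phi)\le C'\alpha w\qquad\text{on }\{\rho>\tfrac12\}, \]
where $C'\geq1$ is universal; in particular it does not depend on $\alpha$ or $L$. We now fix $\alpha\le1/(8C')$. Then $e(\tilde\phi)\le w_{1/2}$. In particular $|\tilde\phi^*g'-g|\le\eta$, so $\tilde\phi$ is admissible. Thus it is an improvement of $\phi_k$. \qed

\section{Proof of the main result}\label{sec_proof}
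We first show that an exact map is determined by its initial values.

\begin{lemma}\label{lem_connected}
If $\M$ is $\eps$-normalized and $\eps\le\ov\eps$, then two exact maps on $\M$ that agree on $\M_0$ are equal.
\end{lemma}

\begin{proof}
On a small connected product neighborhood, an exact map is a time-independent local isometry. So the set of points near which the two maps agree is open and closed, and it contains $\M_0$. It remains to show that every component $W$ of $\M$ meets $\M_0$.

Suppose not. Let $m:=\inf_Wu>0$, and let $x\in W$ be any point with $u(x)\le2m$. Since $Q^*(x)\subset W$ does not reach time $0$, we have $\ell(x)\ge c\rho(x)$. In the standard chart at $x$, before rescaling, choose a bump function $\xi$ with $\xi(x)=1$ and $|(\D_t-\Delta)\xi|\le Cm$ that vanishes on the parabolic boundary. There $u\ge m$ and $(\D_t-\Delta)u\ge cm^2$, by Lemma~\ref{lem_local}(c). The maximum principle gives $u\ge m+c'm\xi$ for a universal $c'>0$. So $u(x)\ge(1+c')m$, which contradicts the definition of $m$.
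\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Proposition~\ref{prop_step}(A) there is a universal $r_0\in(0,\ov\eps\,]$ such that every $s$-comparison on a pair of type (A) has an improvement, provided that $\eps,\tau,s\le r_0$. Set $\eps_{\can}:=r_0$. Rescale the two spacetimes so that the canonical neighborhood assumption holds wherever $|{\Rm}|\ge1$, and restrict them to $[0,\tau]$. Here $\tau:=\min\{\tau_0,T\}$, and $\tau_0\le r_0$ is a small universal constant.

If $\tau_0\le cr_0^2$, then by Lemma~\ref{lem_local}(a) the map
\[ \phi_0(x):=\big(\iota(x(0))\big)(t(x)) \]
is defined on $\{\rho>r_0\}$. It has $V=0$. The metrics $g$ and $\phi_0^*g'$ are Ricci flows with the same initial values, and both satisfy $|{\Rm}|\le Cu$ and $|\nabla{\Rm}|\le Cut^{-1/2}$. Integrating the evolution equations of the metrics and of their connections gives $|h|\le Cut$ and $|\nabla h|\le Cu\sqrt t$. Hence
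\[ e(\phi_0)\le Cu\sqrt{\tau_0}\le\eta r_0^3u^2 \]
if $\tau_0$ is small enough. So $\phi_0$ is an $r_0$-comparison.

We improve $\phi_0$ infinitely many times. Lemmas~\ref{lem_converge} and~\ref{lem_round}(a) then give an exact map $I:\M_{[0,\tau]}\to\M'_{[0,\tau]}$ that extends $\iota$. In the same way $\iota^{-1}$ extends to an exact map $I'$. By Lemma~\ref{lem_connected}, the map $I$ is unique, and $I'\circ I$ and $I\circ I'$ are the identity maps. This proves the theorem on $[0,\tau]$.

The parts of the two spacetimes from time $\tau$ on satisfy the same hypotheses, with the same normalization, and $I$ identifies their initial slices. As $\tau_0$ is universal, repeating the argument covers $[0,T]$. The resulting maps preserve $\D_t$, so they fit together smoothly.
\end{proof}

\end{document}
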